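\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\oooo}{\overline}
\newcommand{\paa}{\partial}
\newcommand{\Or}{{\rm Or}}
\DeclareMathOperator{\cok}{cok}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{problem}[lemma]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{notations}[lemma]{Notations}
\newtheorem{remarks}[lemma]{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title[Diffeomorphism types of links]
{The diffeomorphism types of the links of isolated hypersurface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}


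\begin{abstract}
The link of an isolated hypersurface singularity in $\C^{n+1}$ is
$(n-2)$-connected and bounds a parallelizable manifold.
Brieskorn (1966) showed that for $n\geq 3$ all homotopy spheres which
bound parallelizable manifolds are links. We prove that the two conditions
characterize the links if $n\geq 4$ is even or if $n\in\{3,7\}$.
In particular, each closed simply connected spin 5-manifold is a link.
For the other odd $n\geq 5$ we realize all possible homology groups, and all
manifolds whose homology has no element of order 4.
The proof constructs connected sums of links, and in one step it applies a method
of Cooper, Hertling and Mase for the integral monodromy to certain trinomials.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main result}\label{c1}

\noindent
This paper studies the link of an isolated hypersurface singularity as an
abstract manifold, and it asks which manifolds arise in this way.
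First we fix the two sets which will be compared.

\begin{definition}\label{t1.1}
All manifolds are smooth, compact and oriented, and diffeomorphisms respect
the orientations. Let $n\geq 3$.

\medskip
(a) $\BB_n$ is the set of diffeomorphism classes of closed $(n-2)$-connected
$(2n-1)$-manifolds which bound a parallelizable manifold. The homotopy spheres
in $\BB_n$ form the finite cyclic group $bP_{2n}$ \cite{KM63}.

\medskip
(b) A {\it singularity} in $k$ variables is a holomorphic germ
$f:(\C^k,0)\to(\C,0)$ with an isolated critical point at 0. Its {\it link}
$K(f)$ is the intersection of $f^{-1}(0)$ with a small sphere around 0.
$\LL_n$ is the set of diffeomorphism classes of links of singularities in
$n+1$ variables.
\end{definition}

Milnor \cite{Mi68} proved $\LL_n\subset\BB_n$, and Brieskorn \cite{Br66}
proved $bP_{2n}\subset\LL_n$. The manifolds in $\BB_n$ were classified long
ago \cite{Sm62b,Wa67,Du77}. This leaves the following problem. It is the
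hypersurface case of the realization problem for links in Koll\'ar's survey
\cite[Problem 1 and no.~63]{Ko13}.

\begin{problem}\label{t1.2}
Which manifolds in $\BB_n$ are links of singularities?
\end{problem}

The earlier results which we know concern special families, mostly
quasihomogeneous ones (see the Remarks \ref{t6.1}). Quasihomogeneous links
satisfy additional restrictions. For example, their Betti number $b_{n-1}$
is even if $n$ is even. Our main result says that in the dimensions
$5$, $13$ and $7,11,15,19,\ldots$ no restriction beyond Milnor's exists.

\begin{theorem}\label{t1.3}
Let $n\geq 3$.

(a) If $n$ is even or $n\in\{3,7\}$, then $\LL_n=\BB_n$.

(b) Let $n$ be odd and $M\in\BB_n$. Some manifold in $\LL_n$ has the same
integral homology as $M$. If $H_{n-1}(M,\Z)$ has no element of order 4,
then $M\in\LL_n$.
\end{theorem}

\begin{corollary}\label{t1.4}
A closed simply connected 5-manifold is the link of a singularity in four
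variables if and only if it is spin.
\end{corollary}

For odd $n\notin\{3,7\}$ our answer is not complete. One explicit series of
connected summands remains undecided, see the Remarks \ref{t6.2}.

One step of the proof draws on the work of Hertling and Mase \cite{HM20} on the cycle
type singularities, which builds on Cooper \cite{Co82}. There the Milnor fiber
is replaced by the set of points where all monomials are nonnegative.
A filtration of this set leads to a description of the Milnor lattice by
cyclic pieces, the Orlik blocks, and by an integer which tells how they are
glued. For the cycle type singularities this integer turns out to be harmless.
We use an analogous set for certain trinomials in two variables.
Here a similar integer and the Seifert form on the monodromy invariant part
can be prescribed. This gives links which generate $\BB_n$ for even $n$.
A second construction shows that their connected sums are again links.

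Section \ref{c2} translates Problem \ref{t1.2} into lattice theory.
Section \ref{c3} treats the integral monodromy of the trinomials.
Section \ref{c4} realizes the generators, and section \ref{c5} realizes
connected sums. Section \ref{c6} puts the pieces together.

\section{Algebraic results}\label{c2}

\noindent
From now on $n\geq 3$ is fixed, and homology has coefficients in $\Z$ unless
stated otherwise. Lemma \ref{t2.3} lists the lattices which have to be
realized. Lemma \ref{t2.5} will help to recognize them.

\begin{definition}\label{t2.1}
A {\it form} is a $\Z$-lattice $L$ with a bilinear form $I$, which is
symmetric and even if $n$ is even, and skew-symmetric if $n$ is odd.
If $n$ is odd and $n\notin\{3,7\}$, a map $q:L\to\Z/2$ with
$q(x+y)=q(x)+q(y)+I(x,y)$ is part of the data. For $n\in\{3,7\}$ all
statements on $q$ are to be ignored.

The cokernel of the map $L\to L^*$ given by $I$ is called $\cok L$.
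The form is {\it unimodular} if $\cok L=0$. We write $L\sim L'$ if
$L\oplus U\cong L'\oplus U'$ for some unimodular forms $U$ and $U'$.
\end{definition}

\begin{theorem}\label{t2.2}\cite{Sm62a,Wa62,KM63}
(a) Consider the $(n-1)$-connected parallelizable $2n$-manifolds with
nonempty $(n-2)$-connected boundary. Associate to such a manifold the group
$H_n$ with the intersection form $I$ and with the map $q$ which records the
normal bundles of embedded $n$-spheres. This is a bijection from
diffeomorphism classes to isomorphism classes of forms.

(b) Denote its inverse by $L\mapsto W(L)$, and put $M(L):=\paa W(L)$. Then
$H_{n-1}(M(L))\cong\cok L$ and $M(L\oplus L')\cong M(L)\# M(L')$.
Each element of $\BB_n$ has the shape $M(L)$.

(c) Consequently, if $L\sim L'$, then $M(L)\cong M(L')\#\Sigma$ for some
$\Sigma\in bP_{2n}$.
\end{theorem}

Let $p$ be a prime number. A unimodular symmetric $\Z_p$-lattice $\Lambda$ is
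called {\it elementary} if it has rank 1, or if $p=2$ and it is even of rank 2.
In the second case there are two isomorphism classes. Their determinants are
3 and 7 modulo 8. The lattice $\Lambda$ with its form multiplied by $m$ is
$\Lambda(m)$.

For even $n$, a power $m>1$ of $p$ and an elementary lattice $\Lambda$, we say
that a form $L$ has {\it type} $(m,\Lambda)$ if $\cok L$ is a finite $p$-group
and $L\otimes\Z_p$ is the orthogonal sum of $\Lambda(m)$ and a unimodular
lattice. The form of rank 1 with $I=0$ is called $Z$.

For odd $n$ and $\varepsilon\in\{0,1\}$, let $Z^\varepsilon$ be the form
$\Z e$ with $q(e)=\varepsilon$. For a prime power $m>1$, let $J_m^\varepsilon$
be the form $\Z e\oplus\Z f$ with $I(e,f)=m$, $q(e)=\varepsilon$ and $q(f)=0$.
We use $J_m^1$ only for even $m$.

\begin{lemma}\label{t2.3}
Let $L$ be a form, and let $r$ be the rank of $\cok L$.

(a) Let $n$ be even. There are finitely many types $(m_i,\Lambda_i)$ such that
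$L\sim rZ\oplus\bigoplus_i L_i$ for any forms $L_i$ of these types.
The $m_i$ divide the order of the torsion subgroup of $\cok L$.

(b) Let $n$ be odd. Then $L$ is equivalent under $\sim$ to a direct sum of forms
$Z^\varepsilon$ and $J_m^\varepsilon$.
If $\cok L\cong\Z$, then $L\sim Z^\varepsilon$. If $\cok L\cong(\Z/m)^2$ for a
prime power $m$, then $L\sim J_m^\varepsilon$. In both cases $\varepsilon=0$
if and only if $q$ vanishes on the radical of $I\bmod 2$.
\end{lemma}

{\bf Proof:}
(a) Write $L=rZ\oplus L'$ with $L'$ nondegenerate. Each lattice
$L'\otimes\Z_p$ is an orthogonal sum of lattices $\Lambda(p^j)$ with $\Lambda$
elementary. Take the summands with $j>0$, for all $p$, as the types.
Then $L'$ and $\bigoplus_iL_i$ have isomorphic discriminant quadratic forms.
By \cite[Theorem 1.3.1]{Ni80}, two nondegenerate even lattices with this
property become isomorphic after adding even unimodular lattices.

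(b) A skew-symmetric lattice is determined by its rank and its cokernel.
So, after adding a unimodular form, $(L,I)$ is the orthogonal sum of a
unimodular lattice, of lattices of rank 1, and of lattices $\Z e\oplus\Z f$
with $I(e,f)=m$ a prime power. We have to normalize $q$ on the last ones.

If $m$ is even, $q$ is linear there, and $SL_2(\Z)$ permutes the three nonzero
linear forms modulo 2 transitively. If $m$ is odd and $q$ vanishes on a nonzero
class modulo 2, then it vanishes on two such classes, and the summand is $J_m^0$.
Otherwise $q(e)=1$. Then add a unimodular form $\Z e'\oplus\Z f'$ with
$I(e',f')=1$ and $q(e')=1$. The pairs $(e+me',f)$ and $(e',f'-f)$ give a new
orthogonal decomposition, and $q(e+me')=0$. So again we obtain $J_m^0$.
The last statements follow from this normal form. \hfill$\Box$

\begin{notations}\label{t2.4}
If $p(t)$ is a product of distinct cyclotomic polynomials, the
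{\it Orlik block} $\Or(p)$ is the lattice $\Z[t]/(p)$ with the automorphism $t$.

For a singularity $f$ in $k$ variables, $H(f)$ is the Milnor lattice, $h$ is the
monodromy, and $V$ is the Seifert form. Its sign is normalized so that
$V(\delta,\delta)=1$ for vanishing cycles $\delta$. The following facts are
classical \cite{AGV88,Le66,Mi68,Sa74}.

(i) $V$ is unimodular, and $V(hx,y)=(-1)^kV(y,x)$. So $h$ respects $V$.

(ii) The triple $(H,V,h)$ of a sum of singularities in disjoint variables is the
tensor product of the triples of the summands. Adding a square keeps $(H,V)$
and replaces $h$ by $-h$.

(iii) $(H(y^m),h)\cong\Or(\frac{t^m-1}{t-1})$. This lattice has a basis
$\delta_1,\ldots,\delta_{m-1}$ with $V(\delta_i,\delta_i)=1$ and
$V(\delta_{i+1},\delta_i)=-1$, and all other values are 0. So $V+V^T$ is the
root lattice $A_{m-1}$. For even $m$ put
$w_m:=\delta_1+\delta_3+\ldots+\delta_{m-1}$. This vector generates the radical
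of $V-V^T$, also modulo 2, and $V(w_m,w_m)=\frac m2$.

(iv) For $k=n+1$ the Milnor fiber is $W(L(f))$, where $L(f)$ is $H(f)$ with
\begin{equation}\label{2.1}
I=s_n\cdot(V+(-1)^nV^T),\qquad q(x)=V(x,x)\bmod 2.
\end{equation}
The sign $s_n$ depends only on $n$. Thus $K(f)=M(L(f))$ and
$\cok L(f)\cong\cok(h-1)$.

(v) If the order of a unit root $\zeta\neq 1$ is not a prime power, then
$1-\zeta$ is a unit. If this applies to all eigenvalues of $h$ and if
$k\geq 3$, then $K(f)$ is a homology sphere.
\end{notations}

\begin{lemma}\label{t2.5}
Let $m>1$ be a power of a prime number $p$. Let $g$ be a singularity such that
all eigenvalues of its monodromy have order prime to $p$.
Let $\Lambda\subset H(g)\otimes\Z_p$ be the generalized eigenspace for the
eigenvalue 1, and let $\rho$ be its rank. Let $f$ be a singularity in $n+1$
variables which is the sum of $g$, of $y^m$ and of an even number of squares.

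Then $V$ is unimodular on $\Lambda$, the group $\cok L(f)$ has order $m^\rho$,
and $L(f)\otimes\Z_p$ is the orthogonal sum of $\Lambda\otimes H(y^m)$ and of
a unimodular lattice.
\end{lemma}

{\bf Proof:}
The characteristic polynomial of the monodromy $h$ of $g$ is
$(t-1)^\rho\chi(t)$ with $\chi(1)$ prime to $p$. Therefore
$H(g)\otimes\Z_p=\Lambda\oplus\ker\chi(h)$. As $h$ respects $V$, this
decomposition is left and right orthogonal.

The eigenvalues for $f$ are the products $\lambda\zeta$, where $\lambda$ is an
eigenvalue of $h$ and $\zeta^m=1\neq\zeta$. If $\lambda\neq1$, the order of
$\lambda\zeta$ is not a prime power. So $\ker\chi(h)\otimes H(y^m)$ is
unimodular. The remaining eigenvalues contribute
$\prod_\zeta(1-\zeta)^\rho=m^\rho$ to the order of the cokernel. \hfill$\Box$

\section{Cells and cycles for a trinomial}\label{c3}

\noindent
This section is about the curve singularity
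\begin{equation}\label{3.1}
g=u^b+u^\beta v^\gamma+v^c\quad\textup{with }b,c,\beta,\gamma\in\N,\quad
\delta:=bc-b\gamma-c\beta>0.
\end{equation}
Here $\N=\{1,2,\ldots\}$. Observe $\delta=(b-\beta)(c-\gamma)-\beta\gamma$.

\begin{notations}\label{t3.1}
Put
\[
r_1:=\gcd(b-\beta,\gamma),\quad r_2:=\gcd(\beta,c-\gamma),\quad
d_1:=\frac{b\gamma}{r_1},\quad d_2:=\frac{c\beta}{r_2}.
\]
The Newton polygon of $g$ has two edges, and $g$ is nondegenerate.
Up to higher order terms, its branches are the $r_1$ branches of
$u^{b-\beta}+v^\gamma$ and the $r_2$ branches of $u^\beta+v^{c-\gamma}$.
We call them branches of the first and second kind.

Write the points of $S^3$ as
$(\sqrt{1-\rho}\,e^{i\theta_1},\sqrt{\rho}\,e^{i\theta_2})$ with
$\rho\in[0,1]$. The arguments of the three monomials are
\[
\xi_1:=b\theta_1,\qquad \xi_0:=\beta\theta_1+\gamma\theta_2,\qquad
\xi_2:=c\theta_2\qquad(\textup{modulo }2\pi).
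\]
After an isotopy, the link is
\[
K(g)=\{\rho=\tfrac14,\ \xi_1=\xi_0+\pi\}\cup
\{\rho=\tfrac34,\ \xi_2=\xi_0+\pi\}.
\]
Let $\widehat G_1$ be the union of the circles $\{\rho=0\}$ and $\{\rho=1\}$
and the torus $\{\rho=\frac12\}$. Adding $r_1+r_2$ open annuli gives
\[
\widehat G:=\widehat G_1\cup\{0<\rho<\tfrac12,\ \xi_1=\xi_0\}
\cup\{\tfrac12<\rho<1,\ \xi_2=\xi_0\}.
\]
The maps $\xi_1$ for $\rho<\frac12$, $\xi_0$ for $\rho=\frac12$, and $\xi_2$
for $\rho>\frac12$ glue to a map $\xi:\widehat G\to S^1$. On its fiber over 0
the dominating monomials are positive. This fiber is the analogue of the set
$G$ in \cite{Co82,HM20}.
\end{notations}

\begin{theorem}\label{t3.2}
(a) Put $e:=\gcd(\beta,\gamma)$. There is an exact sequence of lattices with
automorphisms
\begin{align*}
0&\to\Or(t^e-1)\to (H(g),h)\to r_1\Or(t^{d_1}-1)\oplus r_2\Or(t^{d_2}-1)\\
&\to\Or(t^b-1)\oplus\Or(t^c-1)\oplus\Or(t^e-1)\to\Or(t-1)\to0.
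\end{align*}
So the characteristic polynomial of $h$ is
\begin{equation}\label{3.2}
\frac{(t-1)(t^{d_1}-1)^{r_1}(t^{d_2}-1)^{r_2}}{(t^b-1)(t^c-1)}.
\end{equation}

(b) The generalized eigenspace for the eigenvalue 1 in $H(g)$ is generated by
the boundary circles $\paa_1,\ldots,\paa_{r_1+r_2}$ of the Milnor fiber.
The only relation is $\sum_j\paa_j=0$. The form $V$ is symmetric there.
For $i\neq j$
\[
V(\paa_i,\paa_j)=\begin{cases}
-(b-\beta)\gamma/r_1^2&\textup{for two branches of the first kind,}\\
-\beta\gamma/(r_1r_2)&\textup{for branches of different kinds.}
\end{cases}
\]

(c) If $\beta$ and $\gamma$ are even and $r_1=r_2=1$, then
$\cok(h+1)\cong\Z\oplus\Z/\delta$.
\end{theorem}

{\bf Proof:}
First we show that $\widehat G$ is a deformation retract of $S^3-K(g)$.
The half $\{\rho\leq\frac12\}$ of $S^3$ arises from
$[0,\frac12]\times S^1\times S^1$ by collapsing circles over $\rho=0$.
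The map $(\rho,\xi_1-\xi_0)$ makes this product a fiber bundle over the annulus
$[0,\frac12]\times S^1$. The link is the fiber over $(\frac14,\pi)$.
The annulus without this point retracts strongly to the union of its boundary
and the segment $[0,\frac12]\times\{0\}$. Lift this deformation with a
connection. The lift is constant over $\rho=0$ and $\rho=\frac12$, so it
descends to $S^3$. The other half is treated in the same way.

Let $A$ and $B$ be the circles $\{\rho=0\}$ and $\{\rho=1\}$. Let $X$ and $Y$
be the $\theta_1$-circle and the $\theta_2$-circle in the torus. These four
circles generate $H_1(\widehat G)$. The degrees of $\xi$ on them are
$b,c,\beta,\gamma$, and these are also their linking numbers with $K(g)$.
So the infinite cyclic cover of $\widehat G$ which $\xi$ defines is homotopy
equivalent to the Milnor fiber, and the deck transformation induces $h$.

(a) We lift the filtration $\widehat G_1\subset\widehat G$ to this cover.
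The circles $A$ and $B$ contribute $\Or(t^b-1)$ and $\Or(t^c-1)$ in degree 0.
The torus lifts to $e$ cylinders and contributes $\Or(t^e-1)$ in the degrees
0 and 1. On the cores of the annuli, $\xi$ has degree $d_1$ or $d_2$.
So an annulus lifts to $d_1$ or $d_2$ strips, and it contributes
$\Or(t^{d_1}-1)$ or $\Or(t^{d_2}-1)$ to the relative homology, in degree 1.
The sequence in (a) is the homology sequence of the pair.

(b) The boundary circles are fixed by $h$ and generate a primitive sublattice
of rank $r_1+r_2-1$. By \eqref{3.2} this is the multiplicity of the eigenvalue 1.
For $i\neq j$, $-V(\paa_i,\paa_j)$ is the linking number of the two components
of the link, so it is the intersection multiplicity of the two branches.
This gives the stated values. For the second one, $\delta>0$ is used.

(c) Now $b$ and $c$ are odd. $\widehat G$ is homotopy equivalent to the
2-complex with one vertex, with the 1-cells $A,B,X,Y$, and with three 2-cells
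for the relations
\[
XY=YX,\qquad A^\gamma=X^\gamma Y^{b-\beta},\qquad
B^\beta=X^{c-\gamma}Y^\beta.
\]
Let $\Z_-$ be the local system which is obtained from $\xi$ by $t=-1$.
By the Wang sequence, $\cok(h+1)\cong H_1(\widehat G,\Z_-)$, because $t+1$ is
injective on $H_0$ of the Milnor fiber.

The local system has the monodromy $-1$ along $A$ and $B$ and the monodromy 1
along $X$ and $Y$. So the 1-cycles have the basis $A-B,X,Y$. As $\gamma$ and
$\beta$ are even, $A$ and $B$ drop out of the boundaries of the 2-cells.
Up to sign, these boundaries are
\[
0,\qquad \gamma X+(b-\beta)Y,\qquad (c-\gamma)X+\beta Y.
\]
The last two vectors are primitive and have the determinant $-\delta$.
\hfill$\Box$

\section{Building blocks}\label{c4}

\noindent
The singularities which will enter the connected sums must have a common shape.
We use the coordinates $x=(x_1,x_2)$, $y=(y_1,\ldots,y_{n-2})$ and $z$ on
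$\C^{n+1}$.

\begin{definition}\label{t4.1}
Fix two different odd prime numbers $a$ and $b$.

(a) A {\it base} is a polynomial
\[
\oooo g=x_1^a+x_2^b+y_1^{e_1}+\ldots+y_{n-2}^{e_{n-2}}
\quad\textup{with }e_k\geq2\textup{ prime to }ab.
\]
It defines the weights $\deg x_1=\frac1a$, $\deg x_2=\frac1b$,
$\deg y_k=\frac1{e_k}$.

(b) A singularity $g(x,y,z)$ is {\it admissible with base} $\oooo g$ if
$g-\oooo g$ is a finite linear combination of monomials
$z^lx^\alpha y^\sigma$ with $l\geq1$ and $\deg(x^\alpha y^\sigma)<1$.
\end{definition}

Most of our examples have the shape
\begin{equation}\label{4.1}
g=\oooo g+z(x_1-\psi),\qquad \psi=x_2^iy_1^k,\quad i\geq 1,\ k\geq0,\quad
\deg\psi<1.
\end{equation}
In the coordinates $x_1'=x_1-\psi$ and $z'=z+(x_1^a-\psi^a)/(x_1-\psi)$ this is
\begin{equation}\label{4.2}
g=x_1'z'+\psi^a+x_2^b+y_1^{e_1}+\ldots+y_{n-2}^{e_{n-2}}.
\end{equation}
So the term $x_1^a$ of the base disappears, and a trinomial as in \eqref{3.1}
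can turn up.

\begin{theorem}\label{t4.2}
Put $\vartheta:=|bP_{2n}|$. Let $a>7$ and $b>8\vartheta a$ be prime numbers
with $a\nmid\vartheta$.

(a) There is one base such that each $\Sigma\in bP_{2n}$ is the link of an
admissible singularity with this base.

(b) Let $n$ be even. There is an admissible $g$ with $L(g)\sim Z$. For each
type $(m,\Lambda)$ with $m$ prime to $ab$, there is an admissible $g$ such that
$L(g)$ has this type.

(c) Let $n$ be odd. Let $L$ be one of the forms $Z^0$, $Z^1$, $J_2^1$, or
$J_m^0$ with $m$ prime to $ab$. There is an admissible $g$ with $L(g)\sim L$.
\end{theorem}

{\bf Proof:}
All exponents $e_k$ which are not specified below are 2.

(a) Take \eqref{4.1} with $\psi=x_2^i$ and $1\leq i\leq8\vartheta$. As $ai<b$,
the part $\psi^a+x_2^b$ of \eqref{4.2} is right equivalent to $x_2^{ai}$.
Now we use \cite{Br66}.

For even $n$ put $e_1=3$. If $ai=6j-1$, the link is $j$ times a fixed generator
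of $bP_{2n}$. As $a$ is prime to $6\vartheta$, all residues of $j$ modulo
$\vartheta$ occur. For odd $n$, the link is the standard sphere if
$ai\equiv1\bmod8$, and it is the Kervaire sphere, which generates $bP_{2n}$,
if $ai\equiv3\bmod8$.

\medskip
(b) Take \eqref{4.1} with $k\geq1$, $e_1=c$ and $e_2=m$. By \eqref{4.2}, $g$ is
right equivalent to the sum of $y_2^m$, of $n-2$ squares, and of the trinomial
\eqref{3.1} with
\[
\beta=ai,\qquad\gamma=ak.
\]
The condition $\delta>0$ implies $\deg\psi<1$.

{\it The form $Z$.} Put $m=2$ and $i=2$. Choose $c>1$ with
$c(b-2a)\equiv1\bmod 2ab$. Then $c$ is prime to $ab$, and
$\gamma:=(c(b-2a)-1)/b$ is a positive multiple of $2a$. We get $\delta=1$, and
thus $r_1=r_2=1$. The monodromy of $g$ is the negative of the monodromy of the
trinomial. Theorem \ref{t3.2} (c) gives $\cok L(g)\cong\Z$, so $L(g)\sim Z$.

{\it The types.} Let $m$ be a power of a prime number $p\notin\{a,b\}$.
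We will choose the trinomial so that $d_1$ and $d_2$ are prime to $p$.
Then Lemma \ref{t2.5} applies because of \eqref{3.2}. Let $\Lambda'$ be the
lattice in Theorem \ref{t3.2} (b), tensored with $\Z_p$. As $V$ is symmetric
on $\Lambda'$, \eqref{2.1} gives
\[
L(g)\otimes\Z_p\cong\Lambda'\otimes A_{m-1}(s_n)\oplus(\textup{unimodular}).
\]
The cokernel of $A_{m-1}$ is cyclic of order $m$. So
$A_{m-1}(s_n)\otimes\Z_p$ is the sum of a unimodular lattice and of a lattice
$\langle\nu m\rangle$ of rank 1, with a unit $\nu$ which depends only on $m$
and $n$. Therefore $L(g)$ has the type $(m,\Lambda'(\nu))$ if $\Lambda'$ is
elementary. It suffices to obtain each elementary lattice as $\Lambda'$.

For rank 1, put $i=1$. Choose a prime number $k>\max(b,p)$ in any given unit
class modulo $8p$, and then a large prime number $c$. Then $\delta>0$,
$r_1=r_2=1$, $d_1=abk$ and $d_2=ac$. Theorem \ref{t3.2} (b) gives
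$\Lambda'=\langle a^2k\rangle$. All square classes in $\Z_p^*$ occur.

For rank 2 and $p=2$, put $k=2$. Choose $i\in\{1,3,5,7\}$ with
$abi\equiv3$ or $7\bmod8$, as desired. Then $b-ai$ is positive and congruent
to 2 modulo 4. Choose a large prime number $c\equiv a\bmod i$. Then $\delta>0$,
$r_1=2$, $r_2=1$, and $d_1=ab$ and $d_2=aci$ are odd. The two branches of the
first kind give a basis of $\Lambda'$. Its Gram matrix is
\[
\begin{pmatrix}\lambda_1+\lambda_2&-\lambda_1\\
-\lambda_1&\lambda_1+\lambda_2\end{pmatrix}
\quad\textup{with }\lambda_1=\frac{a(b-ai)}2,\quad\lambda_2=a^2i.
\]
$\lambda_1$ and $\lambda_2$ are odd, so $\Lambda'$ is even. The determinant is
$\lambda_2(2\lambda_1+\lambda_2)=a^3bi\equiv abi\bmod8$.
So both elementary lattices of rank 2 occur.

\medskip
(c) {\it The forms $Z^\varepsilon$.} Take \eqref{4.1} with $\psi=x_2^i$ and
$i\in\{2,4\}$. Then $g$ is right equivalent to the sum of $x_2^{ai}$ and $n$
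squares. By the Notations \ref{t2.4} (iii), $\cok L(g)\cong\Z$, and $q$ has the
value $\frac{ai}2\bmod2$ on the generator of the radical. By Lemma
\ref{t2.3} (b), $i=4$ gives $Z^0$, and $i=2$ gives $Z^1$.

{\it The forms $J_m^\varepsilon$.} Let $m$ be a power of $p\notin\{a,b\}$.
Put $e_1=m$, choose a prime number $r>\max(b,p)$, and put
\[
g:=\oooo g+x_1x_2z+z^r.
\]
This is admissible. It is the sum of $y_1^m$, of $n-3$ squares, and of the cusp
singularity $T_{a,b,r}$. The following is known from the Dynkin diagram of
$T_{a,b,r}$ \cite{Ga74}. Its monodromy $h$ has the characteristic polynomial
$(t^a-1)(t^b-1)(t^r-1)/(t-1)$, and $\cok(h-1)$ is the sum of $\Z$ and of a group
of order
\[
D:=abr-ab-ar-br.
\]
So Lemma \ref{t2.5} applies with $\rho=2$, and $\cok L(g)$ has order $m^2$.
Since $H(y_1^m)$ is an Orlik block, this cokernel is a quotient of $\Lambda$,
so two elements generate it. A finite cokernel of a skew-symmetric form is the
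sum of two isomorphic groups. Thus $\cok L(g)\cong(\Z/m)^2$.
By Lemma \ref{t2.3} (b), this finishes the case of odd $m$.

Let $p=2$. $\Lambda$ has a basis $u_1,u_2$ with $hu_1=u_1$ and
$hu_2=u_2+D'u_1$, where $D'/D\in\Z_2^*$. The relation $V(hx,y)=-V(y,x)$ gives
\[
V(u_1,u_1)=0,\quad V(u_2,u_1)=-V(u_1,u_2),\quad
2V(u_2,u_2)=-D'V(u_1,u_2).
\]
As $V$ is unimodular on $\Lambda$, $V(u_1,u_2)$ is a unit. Modulo 2, $V$ is
symmetric on $\Lambda$. So the radical of $I\bmod2$ is $\Lambda\otimes w_m$, and
\[
q(u_1\otimes w_m)=0,\qquad q(u_2\otimes w_m)=\frac D2\cdot\frac m2\bmod2.
\]
$D$ is even, and $ab-a-b$ is odd. So a suitable choice of $r\bmod4$ makes
$\frac D2$ even or odd, as desired. The first choice gives $J_m^0$.
For $m=2$, the second choice gives $J_2^1$. \hfill$\Box$

\section{Connected sums of links}\label{c5}

\noindent
We will construct a singularity whose link contains the complements of the
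knots $K(\oooo g_i)\subset K(g_i)$ for given admissible singularities $g_i$.
The first lemma identifies a manifold which is glued from such pieces.

\begin{lemma}\label{t5.1}
Let $K_i=M(L_i)$ for $i=0,\ldots,r$. For $i\geq1$ let $S_i$ be a homology sphere
of dimension $2n-3$. Put $T_i:=S_i\times D^2$. Suppose that we have oriented
decompositions
\[
S^{2n-1}=T_i\cup E_i^0,\qquad K_i=T_i\cup E_i,\qquad
K_0=X\cup E_1^0\cup\ldots\cup E_r^0,
\]
where the pieces are glued along the manifolds $\paa T_i$ and where the $E_i^0$
are disjoint in $K_0$. Suppose furthermore the following.

(i) $S_i$ is homologous to 0 in $K_i$.

(ii) The spin structures of $K_0$ and of $S^{2n-1}$ agree on each $E_i^0$.

(iii) $K:=X\cup E_1\cup\ldots\cup E_r$ is $(n-2)$-connected.

\noindent
Then $K\cong K_0\#K_1\#\ldots\#K_r$.
\end{lemma}

{\bf Proof:}
Put $W_i:=W(L_i)$. For each $i\geq1$, glue a ball $D_i^{2n}$ with reversed
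orientation to $W_0$ along $E_i^0$, and glue $W_i$ to this ball along $T_i$.
The result is a simply connected manifold $Y$ with $\paa Y=K$.
It is spin because of (ii) and $H^1(T_i,\Z/2)=0$.

By Alexander duality, $E_i^0$ has the homology of a circle. $T_i$ has the
homology of $S^{2n-3}$. Their reduced homology groups map to 0 in the adjacent
pieces. For $n=3$ this uses (i). The Mayer--Vietoris sequence gives
\[
H_2(Y)\cong\Z^r,\qquad H_n(Y)\cong\bigoplus_{i=0}^rH_n(W_i),\qquad
H_{2n-2}(Y)\cong\Z^r,
\]
and the other reduced homology groups vanish.

The $i$-th generator of $H_2(Y)$ consists of two disks, in $W_0$ and in
$D_i^{2n}$, which bound a meridian of $S_i$. The $i$-th generator of
$H_{2n-2}(Y)$ consists of two chains, in $D_i^{2n}$ and in $W_i$, which bound
$S_i$. Their intersection number is the linking number $\pm1$ of $S_i$ with its
meridian. Generators with different indices do not meet.
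So the intersection pairing between $H_2(Y)$ and $H_{2n-2}(Y)$ is unimodular.

Represent the basis of $H_2(Y)$ by disjoint embedded 2-spheres. Their normal
bundles are trivial, because $Y$ is spin. As $n+2<2n$, we can assume that they
miss $n$-dimensional spines of the handlebodies $W_i$. Remove tubular
neighborhoods of the spheres and call the rest $Y^\circ$. The groups
$H_j(Y,Y^\circ)$ vanish for $j<2n-2$. The map
$H_{2n-2}(Y)\to H_{2n-2}(Y,Y^\circ)\cong\Z^r$ is given by the intersection
pairing, so it is surjective. Hence $H_j(Y^\circ)\cong H_j(Y)$ for $j\leq2n-3$.

Now complete the surgeries by gluing in $r$ copies of $D^3\times S^{2n-3}$.
The new 3-cells kill a basis of $H_2$. The resulting manifold $Y'$ is
$(n-1)$-connected, and $\paa Y'=K$. It contains disjoint copies of
$W_0,\ldots,W_r$, and these induce an isomorphism
$\bigoplus_iH_n(W_i)\to H_n(Y')$. By (iii), $Y'$ has the homotopy type of a
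bouquet of $n$-spheres. Its tangent bundle is stably trivial on them, so $Y'$
is parallelizable. Its form is $L_0\oplus\ldots\oplus L_r$.
Theorem \ref{t2.2} gives the claim. \hfill$\Box$

\begin{theorem}\label{t5.2}
Fix two different odd prime numbers $a$ and $b$. For $i=1,\ldots,r$ let
$\oooo g_i$ be a base, and let $\GG_i$ be a finite set of admissible
singularities with the base $\oooo g_i$. Then there is a homotopy sphere
$\Sigma_0\in bP_{2n}$ with
\[
\Sigma_0\#K(g_1)\#\ldots\#K(g_r)\in\LL_n\qquad
\textup{for all }g_1\in\GG_1,\ldots,g_r\in\GG_r.
\]
\end{theorem}

{\bf Proof:}
Write $P:=x_1^a+x_2^b$ and $\oooo g_i=P+c_i$ with $c_i=\sum_ky_k^{e_{ik}}$.
Let $e$ be the product of all $e_{ik}$. It is prime to $ab$.

\medskip
{\bf Step 1: A family of polynomials.}
Choose different points $p_1,\ldots,p_r\in\C^{n-2}$ with maximal ideals
$\mm_1,\ldots,\mm_r$. Choose a number $l_0\geq2e$ which is larger than the
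determinacy degrees of all $c_i$. Choose polynomials $\eta_i(y)$ with
$\eta_i\equiv1\bmod\mm_i^{l_0}$ and $\eta_i\in\mm_j^{l_0}$ for $j\neq i$.

Next choose a large number $d$ with
\begin{equation}\label{5.1}
\gcd(d,ab)=1,\qquad d\equiv n\bmod2,
\end{equation}
and a homogeneous polynomial $Q(y,z)$ of degree $d$ with three properties:
\begin{itemize}
\item[(Q1)] $Q(y,1)\equiv c_i(y-p_i)\bmod\mm_i^{l_0}$ for all $i$.
\item[(Q2)] The hypersurface $Q(y,1)=0$ is smooth outside of $p_1,\ldots,p_r$.
\item[(Q3)] $Q(y,0)$ has an isolated singularity.
\end{itemize}
For large $d$, (Q1) has solutions, and they have no common zeros in
${\mathbb P}^{n-2}$ apart from the $p_i$. By Bertini's theorem a general
solution satisfies (Q2) and (Q3).

Finally choose a large number $N$ with
\begin{equation}\label{5.2}
N\equiv0\bmod ab,\qquad N\equiv d\bmod2e.
\end{equation}
The numbers $N_{ik}:=(N-d)/e_{ik}$ are even integers. The maps
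\[
\Phi_i(x,y,z):=\bigl(z^{N/a}x_1,\ z^{N/b}x_2,\
(zp_{ik}+z^{1+N_{ik}}y_k)_{k=1,\ldots,n-2},\ z\bigr)
\]
are automorphisms of $\C^n\times\C^*$. Given $g_i\in\GG_i$, put
\[
R_i:=z^N\cdot\eta_i(y/z)\cdot(g_i-\oooo g_i)\circ\Phi_i^{-1}.
\]
A monomial $z^lx^\alpha y^\sigma$ in $g_i-\oooo g_i$ contributes the term
$z^sx^\alpha(y/z-p_i)^\sigma\eta_i(y/z)$, where
\[
s=l+N-N\deg x^\alpha-(N-d)\deg y^\sigma>N\bigl(1-\deg(x^\alpha y^\sigma)\bigr).
\]
The last bracket is positive. So for large $N$, $R_i$ is a polynomial which is
divisible by $z^{d+1}$. For $\tau\in[0,1]$ define
\[
f_\tau:=P+Q+(1-\tau)z^{N+1}+\tau\sum_{i=1}^rR_i,\qquad
g_{i,\tau}:=z^{-N}f_\tau\circ\Phi_i.
\]
An element of $\mm_i^{l_0}$, evaluated at $y/z$, is pulled back by $\Phi_i$ to a
multiple of $z^{2(N-d)}$. Apply this to the error in (Q1), to $\eta_i-1$, and
to $\eta_j$ for $j\neq i$. It gives
\begin{equation}\label{5.3}
g_{i,\tau}\equiv\oooo g_i+(1-\tau)z+\tau(g_i-\oooo g_i)
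\mod z^{N-2d}\,\C[x,y,z].
\end{equation}
So $g_{i,0}$ is nonsingular at 0. For large $N$, $g_{i,1}$ is right equivalent
to $g_i$, by finite determinacy. As the sets $\GG_i$ are finite, one number $N$
works for all choices of the $g_i$. Then $f_0=P+Q+z^{N+1}$ does not depend on
these choices.

\medskip
{\bf Step 2: Decompositions of the links.}
Let $B\subset\C^n$ be the closed unit ball, and let $D\subset\C$ be a small
closed disk around 0. For $z=0$, the functions $f_\tau$ and $g_{i,\tau}$
restrict to $\oooo f:=P+Q(y,0)$ and to $\oooo g_i$. These are quasihomogeneous
singularities, so their zero sets are transversal to $\paa B$.
For $z\in D-\{0\}$, the sets $B_i(z):=\Phi_i(B\times\{z\})$ are disjoint and lie
in the interior of $B\times\{z\}$.

\medskip
{\bf Claim:} {\it If $D$ is small enough, then for all $z\in D-\{0\}$ and
$\tau\in[0,1]$ the singular points of $\{f_\tau(\cdot,z)=0\}$ in $B$ lie in the
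interiors of the sets $B_i(z)$.}

\medskip
We count critical points with multiplicities. $f_\tau(\cdot,z)$ has
$\mu(\oooo f)$ critical points in $B$, where $\mu$ denotes the Milnor number.
By \eqref{5.3}, $\mu(\oooo g_i)$ of them lie in the interior of $B_i(z)$.
For $z\to0$ and any choice of the roots,
\[
z^{-d}f_\tau(z^{d/a}x_1,z^{d/b}x_2,zy,z)\longrightarrow P(x)+Q(y,1),
\]
uniformly in $\tau$ and locally uniformly in $(x,y)$. In these coordinates
$B_i(z)$ shrinks to the point $(0,p_i)$. By (Q3) and B\'ezout's theorem, the limit
has $\mu(\oooo f)$ critical points in $\C^n$. By (Q1) and (Q2), those with value
0 are the points $(0,p_i)$, with the multiplicities $\mu(\oooo g_i)$.
The others give $\mu(\oooo f)-\sum_i\mu(\oooo g_i)$ critical points of
$f_\tau(\cdot,z)$ which lie outside of all $B_i(z)$ and have nonzero values.
No critical point is left over. The Claim is proved.

\medskip
For $\tau\in\{0,1\}$, the hypersurface $g_{i,\tau}=0$ is smooth near 0, except
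possibly at 0. The function $z$ on it has no small critical values apart from 0.
So the sets $\{g_{i,\tau}(\cdot,z)=0\}\cap B$ are smooth for $z\in D-\{0\}$.
With the Claim this shows that $f_0$ and $f_1$ have isolated critical points
at 0.

The links of $f_0$, $f_1$, $g_{i,0}$ and $g_{i,1}$ are the intersections of their
zero sets with $\paa(B\times D)$, with the corners rounded (see e.g.\
\cite{Du83} for the independence of the chosen neighborhood). Put
\[
T_{i,\tau}:=g_{i,\tau}^{-1}(0)\cap(\paa B\times D),\qquad
E_{i,\tau}:=g_{i,\tau}^{-1}(0)\cap(B\times\paa D).
\]
$\Phi_i$ embeds $E_{i,\tau}$ into $f_\tau^{-1}(0)\cap\paa(B\times D)$. Let
$X_\tau$ be the closure of the complement of these $r$ images. By the Claim and
by transversality, the $X_\tau$ form a smooth family of compact manifolds with
corners over $[0,1]$. The same holds for the manifolds
$T_{i,\tau}\cong K(\oooo g_i)\times D$.

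Trivialize first the families $T_{i,\tau}$. Then use Ehresmann's theorem to
extend the induced trivialization of $\bigcup_i\Phi_i(\paa T_{i,\tau})$ to
$X_\tau$. With $E_i^0:=E_{i,0}$ and $E_i:=E_{i,1}$ we obtain
\begin{align*}
S^{2n-1}&=T_i\cup E_i^0,& K(f_0)&=X\cup E_1^0\cup\ldots\cup E_r^0,\\
K(g_i)&=T_i\cup E_i,& K(f_1)&=X\cup E_1\cup\ldots\cup E_r.
\end{align*}
The orientations fit, because the maps $\Phi_i$ are holomorphic.

\medskip
{\bf Step 3: The hypotheses of Lemma \ref{t5.1}.}
The orders of all eigenvalues of the monodromy of $\oooo g_i$ are multiples of
$ab$. So $S_i:=K(\oooo g_i)$ is a homology sphere. It is parallel to the boundary
of a fiber of $E_i\to\paa D$, which gives (i). Condition (iii) holds, as
$K(f_1)$ is a link.

A holomorphic $n$-form without zeros on a complex $n$-manifold defines a spin
structure. Two such forms define the same spin structure if their quotient has
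a square root. The unique spin structures of $K(f_0)$ and $S^{2n-1}$ come from the
Gelfand--Leray forms on the zero sets of $f_0$ and $g_{i,0}$. These satisfy
\[
\Phi_i^*\,\frac{dx\wedge dy\wedge dz}{df_0}
=z^\kappa\,\frac{dx\wedge dy\wedge dz}{dg_{i,0}},\qquad
\kappa=\frac Na+\frac Nb+\sum_{k=1}^{n-2}(1+N_{ik})-N.
\]
As $a$ and $b$ are odd and the $N_{ik}$ are even, \eqref{5.1} and \eqref{5.2}
give $\kappa\equiv N+n\equiv0\bmod2$. This is (ii). Lemma \ref{t5.1} yields
\[
K(f_1)\cong K(f_0)\#K(g_1)\#\ldots\#K(g_r).
\]

{\bf Step 4: $K(f_0)$ is a homotopy sphere.}
We have $f_0=P+F$ with $F=Q+z^{N+1}$. Blow up the origin of $\C^{n-1}$.
By (Q1)--(Q3), at each point of the exceptional divisor the pull back of $F$ is
in suitable local coordinates one of the germs
\[
u^d,\qquad u^dv,\qquad z^d\bigl(c_i(y)+z^{N+1-d}\bigr).
\]
For the first two germs, the eigenvalues of the monodromy on the cohomology of
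the Milnor fiber are $d$-th unit roots. The third germ is quasihomogeneous of
degree 1 for the weights $\frac1{N+1}$ and $\frac{N+1-d}{(N+1)e_{ik}}$.
So the order of its monodromy divides $(N+1)e$.

Nearby cycles commute with proper direct images \cite[section 4.2]{Di04}.
Therefore each eigenvalue of the monodromy of $F$ occurs for one of these germs.
By \eqref{5.1} and \eqref{5.2}, its order is prime to $ab$. The eigenvalues for
$P$ have the order $ab$. So the orders of all eigenvalues for $f_0$ are multiples
of $ab$. Hence $\Sigma_0:=K(f_0)$ is a simply connected homology sphere, and it
lies in $bP_{2n}$. \hfill$\Box$

\section{Proof of the main result}\label{c6}

\noindent
{\bf Proof of Theorem \ref{t1.3}:}
Let $M\in\BB_n$. Write $M=M(L)$ by Theorem \ref{t2.2}. Choose prime numbers $a$
and $b$ as in Theorem \ref{t4.2} which do not divide the order of the torsion
subgroup of $\cok L\cong H_{n-1}(M)$.

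Decompose $L$ as in Lemma \ref{t2.3}. Suppose that $n$ is even, or that
$n\in\{3,7\}$, or that $\cok L$ has no element of order 4. Then all summands
are covered by Theorem \ref{t4.2} (b) or (c). For $n\in\{3,7\}$ this uses that
there is no map $q$, so that $J_m^1=J_m^0$. We get admissible singularities
$g_1,\ldots,g_{r-1}$ with $L\sim L(g_1)\oplus\ldots\oplus L(g_{r-1})$.
By Theorem \ref{t2.2} (c),
\[
M\cong K(g_1)\#\ldots\#K(g_{r-1})\#\Sigma\qquad
\textup{for some }\Sigma\in bP_{2n}.
\]
Put $\GG_i:=\{g_i\}$ for $i<r$. By Theorem \ref{t4.2} (a), there is a finite set
$\GG_r$ of admissible singularities with a common base whose links are all
elements of $bP_{2n}$. Let $\Sigma_0$ be the homotopy sphere which Theorem
\ref{t5.2} gives for $\GG_1,\ldots,\GG_r$. Choose $g_r\in\GG_r$ with
$\Sigma_0\#K(g_r)\cong\Sigma$. Then Theorem \ref{t5.2} says $M\in\LL_n$.

It remains to consider odd $n$ and arbitrary $L$. Replace each summand $J_m^1$
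by $J_m^0$. The cokernel does not change, and the argument above applies to the
new form. By Poincar\'e duality, the resulting link has the same homology
as $M$. \hfill$\Box$

\bigskip
{\bf Proof of Corollary \ref{t1.4}:}
A link bounds a parallelizable manifold, so it is spin. Conversely, by
\cite{Sm62b} a closed simply connected spin 5-manifold is determined by $H_2$,
and this group has the shape $\Z^r\oplus A\oplus A$ with $A$ finite.
Each such group is the cokernel of a skew-symmetric form. So the manifold lies
in $\BB_3=\LL_3$. \hfill$\Box$

\begin{remarks}\label{t6.1}
(i) Section \ref{c3} follows the method of \cite{Co82} and \cite{HM20}.
The set on which the monomials are positive is due to Cooper. Hertling and Mase
showed that its filtration does not split in a monodromy invariant way, and they
determined the extension. The number $\delta$ in Theorem \ref{t3.2} (c) plays the
role of the constant $c$ in their lattices ${\rm Lo}^{(d,c)}$. Similar skeleta
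for triangulated Newton polytopes were constructed in \cite{RSTZ14}. Formula
\eqref{3.2} and Theorem \ref{t3.2} (b) are also special cases of well known
results on plane curves \cite{EN85}. Orlik's conjecture, which is the subject of
\cite{HM20}, is not used here.

(ii) The closest earlier results on Problem \ref{t1.2} which we know are the
following. Brieskorn's theorem \cite{Br66} enters through Theorem
\ref{t4.2} (a). Durfee and Kauffman \cite{DK75,Du77} determined the links in
several series of Brieskorn--Pham singularities. Boyer and Galicki \cite{BG06}
introduced the set of quasihomogeneous links in $\BB_n$. They realized a number
of manifolds without torsion, and for even $n$ all manifolds with
$H_{n-1}\cong\Z/3$. Ishikawa and Katanaga \cite{IK26} study the links of compound
Du Val singularities. For isolated singularities which need not be
hypersurfaces, Kapovich and Koll\'ar \cite{KK14} realized all finitely presented
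fundamental groups.

(iii) Quasihomogeneous singularities cannot suffice for Theorem \ref{t1.3}.
For example, the simply connected spin 5-manifold with
$H_2\cong(\Z/2)^2\oplus(\Z/4)^2$ has no circle action without fixed points
\cite[Theorem 3]{Ko06}. So it is not the link of any quasihomogeneous
singularity, of any embedding dimension. By Corollary \ref{t1.4} it is the link
of a hypersurface singularity.

(iv) Section \ref{c5} combines three known ideas. The polynomial $Q+z^{N+1}$
belongs to a Iomdin series \cite{Io74,Si90}, and prescribing singular points of
the tangent cone is familiar from the superisolated singularities \cite{Lu87}.
The exchange of knot complements in Lemma \ref{t5.1} is a higher dimensional
version of splicing \cite{EN85}. The use of two coprime exponents in order to
obtain homotopy spheres goes back to \cite{Br66}.
\end{remarks}

\begin{remarks}\label{t6.2}
(i) Let $n$ be odd and $n\notin\{3,7\}$. The proof above shows $M(L)\in\LL_n$
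whenever $L$ has a decomposition as in Lemma \ref{t2.3} (b) without summands
$J^1_{2^k}$ with $k\geq2$. We do not know whether the manifolds $M(J^1_{2^k})$
with $k\geq2$ are links. The cusp singularities in the proof of Theorem
\ref{t4.2} (c) do not give them, because there $q$ contains the factor
$\frac m2$.

(ii) The hypothesis $n\geq3$ is essential. Which 3-manifolds are links of
hypersurface singularities is a problem of a different nature \cite{Ne17},
and this paper says nothing about it.
\end{remarks}

\end{document}
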